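\documentclass{amsart}

\usepackage{a4,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbf C}
\def\R{\mathbf R}
\def\Z{\mathbf Z}
\def\F{\mathbf F}
\def\RP{\mathbf{RP}}
\def\CP{\mathbf{CP}}
\def\cO{\mathcal O}
\def\cZ{\mathcal Z}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\dbar{\bar\partial}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\ret}{ret}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator*{\colim}{colim}

\title{Analytic cycles on Stein manifolds with conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that an integral cohomology class of a Stein manifold is the class
  of an analytic cycle if and only if it lifts to complex cobordism. It is the
  class of a closed complex submanifold of codimension~$c$ if and only if it is
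  induced from the Thom class of~$MU(c)$. For Stein manifolds this turns the
  question of Borel and Haefliger on non-singular representatives into pure
  homotopy theory. Both results hold with approximation and in the presence of
  an antiholomorphic involution. They also give a characterisation of Stein
  conjugation spaces by analytic cycles.
\end{abstract}

\maketitle

\section{Statement of the results}
\noindent
Let $X$ be a Stein manifold of dimension~$n$ on which the
group~$G=\{1,\tau\}$ acts through an antiholomorphic involution. On~$\C^N$ the
action is complex conjugation. Unless we say otherwise, subsets are invariant,
and maps, bundles, sections and homotopies are equivariant. A Stein manifold
without involution fits into this setting after one adds a conjugate copy.

A \emph{finite cycle} of codimension~$c\ge1$ over an open set~$U\subset X$ is a
proper holomorphic map~$f\colon Z\to U$ with finite fibres, where $Z$ is a
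complex manifold of pure dimension~$n-c$ with an antiholomorphic involution.
We call it \emph{embedded} if $f$ is an embedding. The Pontryagin--Thom
construction assigns to a finite cycle a map from~$U$ to
$$
  W_c=\colim_N\Omega^{\C^N}MU(N+c),
$$
and to an embedded one a map to the Thom space~$MU(c)$. These maps are unique
up to contractible choice. The set~$MR^c(X)=[X,W_c]$ is Landweber's Real
cobordism group. It maps to~$H_G^{2c}(X;\Z(c))$, where $\tau$ acts on~$\Z(c)$
by~$(-1)^c$. Without involution, this is the usual map
$MU^{2c}(X)\to H^{2c}(X;\Z)$.

The class~$x\in H_G^{2c}(X;\F_2)$ of a finite cycle and the
class~$y\in H^c(X^\tau;\F_2)$ of its real locus are related by
\begin{equation}\label{conj}
  r_G(x)=\sum_{i=0}^c\Sq^i(y)\,u^{c-i},
\end{equation}
where $r_G$ is the restriction to~$H_G^*(X^\tau;\F_2)=H^*(X^\tau;\F_2)[u]$.
This is the conjugation equation of Hausmann--Holm--Puppe~\cite{HHP} in the
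form determined by Franz--Puppe~\cite{FP}. It holds for cycles because it holds
for the Thom class of~$MU(N+c)$. So it restricts the classes of cycles by way
of their lift to cobordism. We prove that the existence of this lift is the
only restriction.

\begin{theorem}\label{cycles}
  For~$c\ge2$, every element of~$MR^c(X)$ is the class of a finite cycle
  over~$X$.
\end{theorem}

\begin{corollary}\label{analytic}
  For~$c\ge1$, a class in~$H_G^{2c}(X;\Z(c))$ is the class of an invariant
  analytic cycle if and only if it lifts to~$MR^c(X)$. In particular, on any
  Stein manifold the analytic classes in~$H^{2c}(X;\Z)$ are exactly those that
  lift to~$MU^{2c}(X)$.
\end{corollary}

We also determine which classes have non-singular representatives.

\begin{theorem}\label{submanifolds}
  For~$c\ge1$, every map~$X\to MU(c)$ is homotopic to the Pontryagin--Thom map
  of a closed complex submanifold of~$X$.
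\end{theorem}

\begin{corollary}\label{smooth}
  On any Stein manifold~$X$, a class in~$H^{2c}(X;\Z)$ is the class of a closed
  complex submanifold if and only if it is induced from the Thom class
  of~$MU(c)$. If $n<4c$, this is the case for every analytic class.
\end{corollary}

Both theorems come with approximation. We say that $f\colon Z\to U$ is
\emph{approximated over} a compact set~$K\subset U$ by finite
cycles~$f_j\colon Z_j\to U_j$ if there are neighbourhoods~$U''\Subset U'$ of~$K$
and open holomorphic embeddings $\iota_j\colon f^{-1}(U')\to Z_j$ such that the
image of~$\iota_j$ contains~$f_j^{-1}(U'')$ and $f_j\iota_j\to f$ uniformly.

\begin{theorem}\label{runge}
  Let $K\subset X$ be compact and $\cO(X)$-convex. Assume that a finite
  (respectively, embedded) cycle~$Z$ represents the class given in
  Theorem~\ref{cycles} (respectively, Theorem~\ref{submanifolds}) over a
  neighbourhood of~$K$. Then the cycles in that theorem can be chosen to
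  approximate~$Z$ over~$K$.
\end{theorem}

Recall that $X$ is a \emph{conjugation space} if, with coefficients in~$\F_2$,
its odd cohomology vanishes and there are an additive section
$\sigma\colon H^*(X)\to H_G^*(X)$ and a degree-halving isomorphism
$\kappa\colon H^*(X)\to H^*(X^\tau)$ such that $r_G(\sigma(x))$ has leading
term~$\kappa(x)u^c$ for all~$x$ of degree~$2c$. In the next statement, invariant
components of~$X$ count as cycles of codimension~$0$.

\begin{corollary}\label{conjugation}
  Let $X$ have the homotopy type of a finite $G$-CW complex. Then $X$ is a
  conjugation space if and only if there are finite cycles whose classes form a
  basis of~$H^*(X;\F_2)$ and whose real loci give a basis
  of~$H^*(X^\tau;\F_2)$. In this case $\kappa$ maps the first basis to the
  second.
\end{corollary}

\section{Proofs}
\noindent
We freely use Cartan's Theorems A and~B, the Oka--Weil theorem and holomorphic
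tubular neighbourhoods of Stein submanifolds \cite[Chapters 2 and~3]{F17}. Their
equivariant versions follow by averaging, or by replacing a section with its
real and imaginary parts. Bertini's theorem is used in the following form. If
finitely many holomorphic sections generate a bundle, then adding almost any
\emph{real} linear combination of them makes a given holomorphic section
transverse to zero. (The exceptional coefficients lie in countably many complex
submanifolds of positive codimension, which meet the real subspace in a null
set.)

Let $J$ be the affine variety of idempotent $k\times k$~matrices of rank~$N+c$,
let $\gamma$ be the bundle of their images, and let
$\Theta=\{(e,v):ev=v\}$ be its total space. The variety~$J$ retracts onto a
Grassmannian, and we increase~$k$ whenever necessary. A \emph{cocycle} on a
$G$-space~$S$ is a map~$(e,v)$ from an open subset of~$S\times\C^N$ to~$\Theta$
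such that the zero set of~$v$ is proper over~$S$. For compact~$S$, this is up to
homotopy the same as a map $S\to\Omega^{\C^N}MU(N+c)$. A finite cycle over a
Stein manifold~$U$ gives a holomorphic cocycle: embed it into~$U\times\C^N$,
write the normal bundle as a summand of a trivial one, and take a tubular
neighbourhood. For embedded cycles one can take~$N=0$.

We need equations with values in a bundle that is defined everywhere. Put
$$
  P=\C^N\times J,\qquad E=\gamma\oplus TJ.
$$
Then $E$ is an algebraic bundle on~$P$ of rank~$\dim P+c$, defined over~$\R$.
The formula $\pi_{e'}(w)=e'w(1-e')+(1-e')we'$ projects matrices
onto~$T_{e'}J$, so a cocycle gives the section
\begin{equation}\label{graph}
  s(x,z,e')=\bigl(e'v(x,z),\ \pi_{e'}(e'-e(x,z))\bigr)
\end{equation}
of~$E$. Near the graph of~$e$, its zeros are the points of this graph
where~$v=0$.

Conversely, take a section of~$E$ over an open subset of~$S\times P$ whose zero
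set is proper over~$S$. Adding the normal coordinate of a tubular neighbourhood
of~$J\subset\C^{k^2}$ turns it into a cocycle, and we call such sections
cocycles, too. For a holomorphic section transverse to zero this yields the
Pontryagin--Thom map of the zero set. For~\eqref{graph} it yields a
stabilisation of~$(e,v)$, up to a homotopy that is natural in~$S$.

A section over the product of a complex manifold~$U$ with an affine variety is
\emph{polynomial} if it is a holomorphic map from~$U$ to a finite-dimensional
space of algebraic sections.

\begin{lemma}\label{polynomial}
  Let $U'\Subset U$ be Stein manifolds, $Q\subset\C^a$ a smooth affine variety
  and $F$ an algebraic bundle on~$Q$, both defined over~$\R$. Let
  $Z\subset U\times Q$ be a closed submanifold, finite over~$U$, with ideal~$I$.
  The following holds over~$U'$.
  \begin{enumerate}
  \item[(a)] Every holomorphic section of~$F$ near~$Z$ is congruent modulo~$I^2$
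    to a polynomial one.
  \item[(b)] Assume that $F$ has rank at least~$\dim Q$, and let $s$ be a
    polynomial section that vanishes on~$Z$ and is transverse to zero there.
    Then there are polynomial sections~$\xi$ of~$I^2F$, arbitrarily small on a
    given compact set, such that $s+\xi$ is transverse to zero and its zero set
    is finite over~$U'$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Over~$U'$, each coordinate~$z_i$ satisfies on~$Z$ a monic equation with
  holomorphic coefficients. So for all large~$d$ there are polynomials
  $q_i(x,z_i)\in I^2$ that are monic of degree~$d$ in~$z_i$. For~(a), extend the
  section modulo~$I^2$ to~$U\times\C^a$ and divide by the~$q_i$. The same
  division gives finitely many polynomial sections of~$I^2F$ that generate~$F$
  outside of~$Z$. Adding a small real combination of them, we can make $s$
  transverse to zero. By Bertini's theorem this can also be done after the
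  following perturbation.

  Choose algebraic generators~$\epsilon_j$ of~$F$. They define a map from~$Q$ to
  a Grassmannian. Let $\bar Q$ be the closure of its graph in the product
  of~$\CP^a$ with that Grassmannian. The bundle~$F$ extends to a bundle~$\bar F$
  on~$\bar Q$ generated by the~$\epsilon_j$, and $\partial=\bar Q\setminus Q$ is
  the preimage of the hyperplane at infinity. The sections~$z_i^d\epsilon_j$
  generate~$\bar F(d)$ along~$\partial$. Since $\dim\partial$ is less than the
  rank of~$F$, a general real combination $\sum c_{ij}z_i^d\epsilon_j$ has no
  zero on~$\partial$.

  Take $d$ larger than the degrees of all sections considered before, and add
  $\sum c_{ij}q_i\epsilon_j$ with small~$c_{ij}$. The result extends to a section
  of~$\bar F(d)$ without zeros on~$U'\times\partial$. Its zero set is proper
  over~$U'$ and has affine fibres, hence is finite.
\end{proof}

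A \emph{holomorphic homotopy} over a compact set~$K$ from~$Z_0$ to~$Z_1$ is a
finite cycle over a neighbourhood of~$K\times[0,1]$ in~$X\times\C$ on which the
last coordinate~$t$ has $0$ and~$1$ as regular values, with fibres $Z_0$
and~$Z_1$. The next lemma is the main analytic step. It reduces approximation in
arbitrary codimension to a problem about divisors.

\begin{lemma}\label{homotopy}
  Let $K\subset L$ be $\cO(X)$-convex compact sets. Let $Z_0$ be a finite cycle
  near~$L$ and $Z_1$ one near~$K$, and assume that they are holomorphically
  homotopic over~$K$. Then $Z_1$ can be approximated over~$K$ by finite cycles
  near~$L$ that are holomorphically homotopic to~$Z_0$ over~$L$. If $X=\C^n$ and
  $Z_0$ is empty, then $Z_1$ can be approximated by algebraic finite cycles
  over~$\C^n$.
\end{lemma}

\begin{proof}
  We shrink $X$ to small Stein neighbourhoods of~$L$ as needed. Let $\cZ$ be the
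  homotopy. We may assume it to be defined over~$U_1\times\Omega$, where $U_1$ is
  Stein and $\Omega$ is a convex neighbourhood of~$[0,1]$.

  We first find compatible equations for $Z_0$ and~$\cZ$. Choose functions that
  embed~$Z_0$ over~$X$, extend them to~$\cZ$ by Theorem~B, and add functions
  divisible by~$t$ to embed~$\cZ$. Do the same with generators of the normal
  bundle. Splittings of surjections of bundles extend by Theorem~B as well. In
  this way we get embeddings $Z_0\subset X\times P$ and
  $\cZ\subset U_1\times\Omega\times P$, together with isomorphisms of their
  normal bundles with~$E$, which agree at~$t=0$. By Lemma~\ref{polynomial}(a),
  there is a polynomial section~$s_0$ over~$X\times P$ that vanishes on~$Z_0$
  with this isomorphism as derivative. By Theorem~B, there is a holomorphic
  section~$s=s_0+tq$ that vanishes transversally on~$\cZ$. Both may have other
  zeros.

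  Let $K'\subset U_1$ be an $\cO(X)$-convex compact neighbourhood of~$K$. Let
  $\cN$ be a compact neighbourhood of~$\cZ$ in~$K'\times[0,1]\times P$ that
  contains no other zeros of~$s$. Approximate~$q$ near~$\cN$ by a polynomial
  section over~$X\times(\C\times P)$, and then apply Lemma~\ref{polynomial}(b)
  with $Q=\C\times P$ and $Z=Z_0\times0$. The zero set~$Y$ of the resulting
  section is a Stein manifold of dimension~$n-c+1$. It is finite over~$X$ and
  contains~$Z_0$ as a smooth divisor.

  Let $Y_U$ be the part of~$Y$ over a Stein neighbourhood~$U\Subset\Int K'$
  of~$K$. If the approximations are good enough, then $Y$ misses the frontier
  of~$\cN$. Moreover, $Y_U\cap\cN$ meets~$\{t=0\}$ in~$Z_0$ and~$\{t=1\}$ in a
  cycle~$Z_1'$ close to~$Z_1$, and $t$ has no critical point on these two
  divisors. Hence the subset of~$Y_U$ where~$t\in[0,1]$ is the disjoint union of
  two closed sets, the part~$Y_{\rm in}$ in~$\cN$ and the rest~$Y_{\rm out}$.

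  Choose a smooth function~$\chi\colon Y_U\to[0,1]$ that equals~$1$
  near~$Y_{\rm in}$ and $0$ near~$Y_{\rm out}$, and put
  $$
    h=1-\chi/t.
  $$
  A pole of~$h$ lies in~$Y_{\rm in}\cap\{t=0\}=Z_0$. At a zero we have
  $t=\chi\in[0,1]$, so it lies in~$Y_{\rm in}\cap\{t=1\}=Z_1'$. Near these sets
  $h=1-1/t$. Therefore $\dbar h/h$ is a smooth $\dbar$-closed form on the Stein
  manifold~$Y_U$, say equal to~$\dbar w$. The function~$g=he^{-w}$ is
  meromorphic with divisor~$Z_1'-Z_0$. In other words, $g$ is a holomorphic
  section of~$\cO_Y(Z_0)$ over~$Y_U$ with zero divisor~$Z_1'$.

  The part of~$Y$ over an $\cO(X)$-convex compact neighbourhood of~$K$ in~$U$ is
  compact and $\cO(Y)$-convex. Approximate $g$ on it by a global
  section~$\tilde g$ of~$\cO_Y(Z_0)$ that is transverse to zero, both on~$Y$ and
  on~$Z_0$. The zero set of~$\tilde g$ is a finite cycle approximating~$Z_1$
  over~$K$. If $g_0$ is the canonical section of~$\cO_Y(Z_0)$, then the pencil
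  $(1-t')g_0+t'\tilde g=0$ is smooth in~$Y\times\C$ and gives the required
  homotopy.

  If $X=\C^n$ and $Z_0$ is empty, no shrinking is needed. The approximation
  of~$s$, the perturbation from Lemma~\ref{polynomial}(b) and~$\tilde g$ can all
  be chosen algebraic.
\end{proof}

A finite cycle near a compact convex set~$C\subset\C^n$ is holomorphicallyhomotopic over~$C$ to the empty one. Indeed, there is a real point~$x_0$ close
to~$C$ over which the cycle is empty, and one can pull back along
$(x,t)\mapsto x_0+t(x-x_0)$.

\begin{lemma}\label{convex}
  Let $C\subset B\subset\C^n$ be compact with $C$ convex. Every embedded cycle
  near~$C$ can be approximated over~$C$ by embedded cycles near~$B$. The same is
  true without involution.
\end{lemma}

\begin{proof}
  Let $C'$ be a small compact convex neighbourhood of~$C$. By
  Lemma~\ref{homotopy}, we can approximate the cycle over~$C'$ by an algebraic
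  finite cycle, which is then embedded over~$C'$. Its image~$\bar Z$ is an
  algebraic set whose singular locus~$\Sigma$ has codimension at least~$2$ and
  misses~$C'$. We claim that the identity of~$C'$ is a uniform limit of real
  polynomial maps $\Phi\colon\C^n\to\C^n\setminus\Sigma$. After a small real
  translation, $\Phi$ is transverse to~$\bar Z$ near~$B$, and
  $\Phi^{-1}(\bar Z)$ is the desired cycle.

  For~$y\notin\Sigma$, the line through~$y$ in a general real direction~$v$
  misses the projective closure of~$\Sigma$. So there is a real polynomial~$q$,
  constant in the direction~$v$, that vanishes on~$\Sigma$ but not at~$y$. The
  flow~$x\mapsto x+\zeta q(x)v$ preserves~$\C^n\setminus\Sigma$. Composing
  finitely many such flows, we obtain a real polynomial map~$F(y,\zeta)$ that
  preserves~$\C^n\setminus\Sigma$, satisfies $F(y,0)=y$, and is a submersion
  in~$\zeta$ at~$\zeta=0$ for all~$y\notin\Sigma$. Over a convex neighbourhood
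  of~$C'$ this derivative has a holomorphic right inverse.

  Put $\Phi_t(x)=x_0+t(x-x_0)$ for a real point~$x_0\in C'$. By the implicit
  function theorem, for a fine subdivision of~$[0,1]$ we have
  $\Phi_{t_{i+1}}=F(\Phi_{t_i},\zeta_i)$ with $\zeta_i$ holomorphic near~$C'$.
  Replacing the~$\zeta_i$ by polynomial approximations proves the claim.
\end{proof}

\begin{lemma}\label{noncritical}
  Let $\rho$ be a smooth strongly plurisubharmonic function on~$X$ without
  critical values in~$[a,b]$, and assume that $\{\rho\le b\}$ is compact. Every
  finite cycle near~$\{\rho\le a\}$ can be approximated over this set by finite
  cycles near~$\{\rho\le b\}$. The same holds for embedded cycles.
\end{lemma}

\begin{proof}
  Embed $X$ into some~$\C^m$. Cover each level set by the interiors of finitely
  many sets~$\beta$, each the intersection of~$X$ with a small closed ball about
  a real point or with two disjoint conjugate balls. These sets are
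  $\cO(X)$-convex. Using the Levi polynomial of~$\rho$ as a coordinate, we get
  equivariant charts in which $\rho$ is strongly convex and the balls are convex.
  Now subtract from~$\rho$, one at a time, small multiples of the members of a
  partition of unity, as in~\cite[\S5.10]{F17}. This reduces the problem to
  passing from~$A$ to~$A'$, where $A\subset A'$ are compact regular sublevel sets
  of strongly plurisubharmonic functions that agree outside a compact subset
  of~$\Int\beta$. The sets $C=A\cap\beta$ and~$B=A'\cap\beta$ are convex, or
  conjugate pairs of convex sets. We have $A'=A\cup B$ and~$C=A\cap B$.

  Let $Z$ be a finite cycle near~$A$. It is holomorphically homotopic over~$C$ to
  the empty cycle. By Lemma~\ref{homotopy} for~$C\subset A$, it is therefore
  holomorphically homotopic over~$A$ to a cycle~$Z^*$ that is empty over~$C$. We
  extend~$Z^*$ by the empty set to a neighbourhood of~$A'$. A second application
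  of Lemma~\ref{homotopy}, to~$A\subset A'$ with $Z_0=Z^*$ and $Z_1=Z$, gives the
  claim.

  Now let $Z$ be embedded. Raising the level slightly, we only have to construct
  cycles over~$\Int A'$ that approximate~$Z$ over compact subsets of~$\Int A$. By
  Lemma~\ref{convex}, there is an embedded cycle~$Z_B$ near~$B$ that is the graph
  of a small holomorphic normal field along~$Z$ over a fixed neighbourhood
  of~$C$. This field extends with a bound to a slightly smaller neighbourhood, by
  Theorem~B and the open mapping theorem. We obtain a holomorphic map~$\psi$,
  arbitrarily close to the identity on a fixed neighbourhood of~$C$, such that
  $\psi^{-1}(Z_B)=Z$ there.

  Let $\ret$ be a holomorphic retraction onto~$X$ from a neighbourhood
  in~$\C^m$. We look for small bounded holomorphic maps $\mu\colon\Int A\to\C^m$
  and $\nu\colon\Int B\to\C^m$ with
  \begin{equation}\label{glue}
    \psi\bigl(\ret(x+\mu(x))\bigr)=\ret(x+\nu(x))\qquad\text{for }x\in\Int C.
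  \end{equation}
  In the chart, this is a smooth equation for~$(\psi,\mu,\nu)$ in real Banach
  spaces of bounded holomorphic maps. Its derivative in~$(\mu,\nu)$
  at~$(\mathrm{id},0,0)$ is~$d\ret(\mu-\nu)$. This is surjective, because every
  bounded holomorphic function~$\lambda$ on~$\Int C$ is a difference of such
  functions on $\Int A$ and~$\Int B$. To see this, take a cut-off
  function~$\theta$ supported in~$\Int\beta$ and equal to~$1$ near the support of
  the difference of the two defining functions. The equation
  $\dbar w=\lambda\dbar\theta$ has a bounded solution on the strongly
  pseudoconvex domain~$\Int A'$, \emph{cf.}~\cite[\S5.8]{F17}, and
  $\lambda=(\theta\lambda-w)-((\theta-1)\lambda-w)$.

  By the surjective implicit function theorem, \eqref{glue} has small solutions
  for $\psi$ close to the identity. The preimage of~$Z$ under~$\ret(x+\mu(x))$
  and the preimage of~$Z_B$ under~$\ret(x+\nu(x))$ then agree over~$\Int C$. By
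  Cauchy's estimates, both maps are locally biholomorphic on any given compact
  subsets of their domains. So the union of the two preimages is the desired
  submanifold.
\end{proof}

For finite cycles, we still have to make the equations holomorphic along the
fibres~$P$. This is done by comparing discriminants.

\begin{lemma}\label{discriminant}
  Let $c\ge2$ and $N\ge1$, and let $\Lambda\subset P$ be compact and
  semialgebraic. Let $V$ be the real vector space of algebraic sections of~$E$
  of degree at most~$d$, and $\Sigma\subset V$ the set of those with a zero
  in~$\Lambda$. Let $\Gamma$ be the space of nowhere vanishing continuous
  sections over~$\Lambda$. Then the connectivity of the map
  $V\setminus\Sigma\to\Gamma$ tends to infinity with~$d$. The same is true
  without involution.
\end{lemma}

\begin{proof}
  We treat the equivariant case; in the other one there are simply no real
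  points. Fix $l\ge2$ and take $d$ so large that the sections in~$V$ assume
  arbitrary values on any $l+1$~orbits and arbitrary $1$-jets at any real point.
  Let $V''$ be a finite-dimensional space of sections that are polynomial in the
  real coordinates of~$P$. Put $V'=V\oplus V''$, and define $\Sigma'\subset V'$
  like~$\Sigma$. With $p=\dim P$, a real zero moves in $p$~real dimensions and
  imposes $p+c$ conditions. For a pair of conjugate zeros both numbers double. So
  having $j\le l+1$ orbits of zeros is a condition of codimension at least~$2j$,
  in~$V$ as well as in~$V'$.

  We first compare cohomology. Embed $\Lambda/G$ semialgebraically into a
  Euclidean space so that any $2l$~points become affinely independent. For
  $j\le l$, let $\cR_j$ be the space of pairs~$(s,y)$, where $s\in V$ and $y$
  lies in the convex hull of at most~$j$ orbits of zeros of~$s$ in~$\Lambda$.
  Define $\cR'_j$ analogously. The projection~$\cR_l\to\Sigma$ is proper. Its
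  fibres are simplices outside the closure of the set of sections with more than
  $l$~orbits of zeros. That closure and its preimage have dimension at most
  $\dim V-2(l+1)+(l-1)$. Hence the projection is an isomorphism in Borel--Moore
  homology in degrees~$\ge\dim V-l-1$. The same holds for~$\cR'_l\to\Sigma'$,
  with $\dim V'$ in place of~$\dim V$.

  Cap product with the orientation class of~$(V'',V''\setminus0)$ defines Gysin
  maps from the Borel--Moore homology of $\Sigma'$ and~$\cR'_l$ to that of
  $\Sigma$ and~$\cR_l$. They commute with the projections. Decompose
  $\cR'_j\setminus\cR'_{j-1}$ according to the number of real vertices of the
  open simplex containing~$y$. Each piece is a vector bundle over a space of
  points~$y$. Since $V$ already assumes all values at the vertices, it is
  isomorphic over~$V''$ to the product of~$V''$ with the corresponding piece
  for~$V$. By the five lemma, the Gysin map for~$\cR'_l$ is an isomorphism. By
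  Alexander duality,
  $$
    H^i(V'\setminus\Sigma';\Z)\to H^i(V\setminus\Sigma;\Z)
  $$
  is an isomorphism for~$i\le l$.

  Next we show that both complements are simply connected. This is clear if the
  discriminants have codimension at least~$3$, so let~$c=2$. We argue for~$V$;
  the proof for~$V'$ is the same. Let $F\subset V$ be the closure of the set of
  sections having, somewhere on~$P$, a non-real zero, two real zeros, or a real
  zero with non-injective derivative along~$P^\tau$. It has codimension at
  least~$4$. The space $I=\{(s,z)\in V\times P^\tau:s(z)=0\}$ is a vector bundle
  over~$P^\tau$, in which the preimage of~$F$ has codimension at least~$2$.
  Outside this preimage, $I$ is injectively immersed in~$V$ with codimension~$2$
  and locally contains~$\Sigma$.

  The group~$\pi_1(V\setminus\Sigma)$ is normally generated by small normal
  circles of~$I$ at points~$(s,z)$ with $z\in\Lambda$ and~$s\notin F$. Since
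  $N\ge1$, no component of~$P^\tau$ is compact. So we can slide such a circle
  along a path in~$I$, avoiding~$F$, to a point with~$z\notin\Lambda$. There it
  is contractible in~$V\setminus\Sigma$.

  By Whitehead's theorem, the inclusion
  $V\setminus\Sigma\to V'\setminus\Sigma'$ is $(l-1)$-connected, for every~$V''$.
  Finally, consider a map from a disc to~$\Gamma$ with a lift
  to~$V\setminus\Sigma$ on the boundary. By the Stone--Weierstrass theorem, it is
  homotopic relative to the boundary to a map into some~$V'\setminus\Sigma'$.
  Hence $V\setminus\Sigma\to\Gamma$ is $(l-1)$-connected, too.
\end{proof}

We recall how critical levels are passed on a Stein manifold, see
\cite[Lemma~6.7]{F03} and \cite[\S\S3.8--3.11]{F17}.

\begin{fact}\label{morse}
  Let $K$ be compact and $\cO(X)$-convex, and let $U$ be a neighbourhood of~$K$.
  There is a strongly plurisubharmonic Morse exhaustion~$\rho$ of~$X$ with
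  regular value~$0$ such that $K\subset\{\rho<0\}$ and $\{\rho\le0\}\subset U$,
  and with the following property. For each critical value~$b$ and all
  small~$\delta>0$ there are a set $A=\{\rho\le b-\delta'\}$ with
  $0<\delta'<\delta$, a union~$\Delta$ of disjoint totally real discs attached
  to~$A$, and a strongly plurisubharmonic function~$\rho'$
  on~$\{\rho<b+3\delta\}$ without critical values in~$(0,2\delta]$ such that
  \begin{gather*}
    \{\rho\le b-\delta\}\subset\{\rho'\le0\}\subset A\cup\Delta,\\
    \{\rho\le b+\delta\}\subset\{\rho'\le2\delta\}\Subset\{\rho<b+3\delta\}.
  \end{gather*}
  Every continuous function on~$A\cup\Delta$ that is holomorphic near~$A$ is a
  uniform limit of functions holomorphic near~$A\cup\Delta$.
\end{fact}

The references do not consider involutions, but their construction is
invariant. One starts with an invariant Morse function that has one orbit of
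critical points on each critical level, and cuts off the terms of order~$\ge3$
near these points. Conjugate critical points are treated in conjugate charts. At
a real critical point, the Hermitian and the holomorphic part of the Hessian are
real, so they can be diagonalised simultaneously over~$\R$. In the resulting
normal form, $\tau$ only changes the signs of some real coordinates. The disc is
the descending coordinate disc, and in the chart $\rho'$ is a function of the
squares of the real coordinates.

\begin{lemma}\label{handle}
  Let $S=A\cup\Delta$ be as in Fact~\ref{morse}. Let $Z$ be a finite cycle
  near~$A$ of codimension~$c\ge2$, and let $\phi\colon S\to W_c$ agree near~$A$
  with its Pontryagin--Thom map. Then $Z$ can be approximated
  over~$\{\rho\le b-\delta\}$ by finite cycles near~$S$ whose Pontryagin--Thom
  maps are homotopic to~$\phi$, by a homotopy that extends the one given by the
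  approximation. The same holds for embedded cycles of codimension~$c\ge1$ and
  maps to~$MU(c)$.
\end{lemma}

\begin{proof}
  Represent $\phi$ by a cocycle~$(e,v)$ that agrees near~$A$ with a holomorphic
  cocycle for~$Z$.

  In the embedded case $N=0$. View~$\Theta$ as a closed submanifold of a vector
  space, with a holomorphic retraction from a neighbourhood. By Theorem~B, the
  $1$-jet of~$(e,v)$ along~$Z$ is that of a holomorphic map from an entire
  neighbourhood of~$A$ to this vector space. The retracted linear homotopy
  between the two maps does not change the zero set near~$Z$. So we may assume
  that $(e,v)$ is, near its zero set, the retraction of a continuous map on~$S$
  that is holomorphic near~$A$. Approximate this map by a holomorphic one, in
  such a way that its retraction is transverse to the zero section of~$\Theta$.
  The part of the preimage of the zero section that lies near the old zero set is
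  the required submanifold.

  For finite cycles, we pass to the section~$s$ of~$E$ given by~\eqref{graph}. By
  Lemma~\ref{polynomial}(a) and a linear homotopy, we may assume that it is the
  restriction of a polynomial section~$s_0$ over a slightly larger sublevel
  set~$A^+$. Choose a continuous function~$\varphi\colon S\times P\to[0,1]$ that
  has compact support in the domain of~$s$ and equals~$1$ near the zero set. We
  call $\varphi^{-1}(1/2)$ the wall.

  Take a fine equivariant triangulation of the pair~$(\Delta,\Delta\cap A^+)$ in
  which each invariant simplex is fixed pointwise. For each simplex~$\omega$
  choose a compact semialgebraic set~$\Lambda_\omega\subset P$ such that
  $\omega\times\Lambda_\omega$ contains the part of the wall over~$\omega$, and
  such that $s$ is defined and non-zero on it. Choose these sets compatibly
  with~$\tau$. Replacing each by the union of those belonging to its cofaces, we
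  have $\Lambda_{\omega'}\supset\Lambda_\omega$ for~$\omega'\subset\omega$.

  Now apply Lemma~\ref{discriminant} simplex by simplex, with a fixed large~$d$.
  For fixed simplices we use the equivariant version, and for one simplex of each
  conjugate pair the version without involution. We obtain a continuous
  map~$\tilde s\colon S\to V\otimes\C$ extending~$s_0$, and a homotopy from $s$
  to~$\tilde s$ through nowhere vanishing sections on the wall, constant
  over~$A^+$. This homotopy extends across~$\{\varphi>1/2\}$, where zeros are
  allowed. Hence the restriction of~$\tilde s$ to~$\{\varphi>1/2\}$ is a cocycle
  homotopic to~$s$ relative to~$A^+$.

  Approximate $\tilde s$ by a holomorphic map from a neighbourhood of~$S$
  to~$V\otimes\C$ that is transverse to zero as a section. It has no zeros on the
  wall. Extending $\varphi$ to a neighbourhood of~$S$, we see that the zeros
  in~$\{\varphi>1/2\}$ form a manifold which is proper over a neighbourhood
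  of~$S$. Its fibres are compact analytic subsets of~$P$, hence finite. This is
  the required cycle.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{cycles}, \ref{submanifolds}
  and~\ref{runge}]
  Let $\phi$ be the given map from~$X$ to $W_c$ or~$MU(c)$. The first two
  theorems are the case~$K=\emptyset$ of the third. A \emph{marking} of a cycle
  over a compact set is a homotopy class of homotopies from its Pontryagin--Thom
  map to~$\phi$. A good approximation of a cycle is joined to it by a short
  homotopy, unique up to homotopy. It therefore inherits a marking.

  Choose $\rho$ as in Fact~\ref{morse}, such that $Z$ is defined and marked
  near~$\{\rho\le0\}$. Let $0=a_0<a_1<\cdots$ be regular values tending to
  infinity, and put~$K_j=\{\rho\le a_j\}$. We claim that a marked cycle
  near~$K_j$ can be approximated over~$K_j$ by marked cycles near~$K_{j+1}$, with
  compatible markings.

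  Between critical levels this is Lemma~\ref{noncritical}. The marking extends
  because the smaller sublevel set is a deformation retract of the larger one. To
  pass a critical level, we first extend the cycle to a neighbourhood of the
  set~$A$ from Fact~\ref{morse}. Using the marking and homotopy extension, we can
  apply Lemma~\ref{handle}. It gives a marked cycle near~$A\cup\Delta$, hence
  near~$\{\rho'\le\epsilon\}$ for some~$\epsilon>0$. Lemma~\ref{noncritical},
  applied to~$\rho'$ on the Stein manifold~$\{\rho<b+3\delta\}$, then takes us
  past the level~$b$. This proves the claim.

  We thus get marked cycles $f_j\colon Z_j\to X$ near~$K_j$, each approximating
  the previous one as well as we please. Let $Z_\infty$ be the increasing union
  of the manifolds~$f_j^{-1}(\Int K_j)$ along the embeddings~$\iota_j$. If the
  errors decrease fast enough, the~$f_j$ converge to a holomorphic
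  map~$f\colon Z_\infty\to X$, and $f^{-1}(K_{j-1})$ is a compact subset
  of~$f_j^{-1}(\Int K_j)$ for all~$j$. So $f$ is proper. Its fibres are compact
  analytic subsets of Stein manifolds, hence finite. If the~$f_j$ are embeddings,
  then so is~$f$, again by choosing the errors small.

  The limit inherits markings over all~$K_j$, each restricting to the previous
  one. By homotopy extension, they can be represented by homotopies that extend
  one another. Together these form a homotopy over~$X$ from the Pontryagin--Thom
  map of~$f$ to~$\phi$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{analytic} and~\ref{smooth}]
  An invariant analytic cycle is the difference of two effective ones. By
  canonical desingularisation~\cite{BM}, each of these is the push-forward of the
  fundamental cycle under a proper equivariant map from a complex manifold. So
  its class lifts to~$MR^c(X)$. For~$c\ge2$ the converse is
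  Theorem~\ref{cycles}. For~$c=1$ it follows from Theorem~\ref{submanifolds},
  because $MU(1)\simeq\CP^\infty$ represents~$H_G^2(-;\Z(1))$, see~\cite{Kahn}.

  The first part of Corollary~\ref{smooth} is immediate from
  Theorem~\ref{submanifolds}. For the second, forget the involution. The
  map~$MU(c)\to W_c$ is $(4c-1)$-connected by Freudenthal's theorem, and $X$ has
  the homotopy type of a complex of dimension at most~$n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{conjugation}]
  Given such cycles, define $\sigma$ by their equivariant classes and $\kappa$ by
  their real loci. Then $X$ is a conjugation space by~\eqref{conj}.

  Conversely, let $X$ be a conjugation space. Write $H^{i,j}$ for Bredon
  cohomology with constant coefficients, in the degree of the
  representation~$\C^j\oplus\R^{i-2j}$. By the purity theorem of
  Pitsch--Ricka--Scherer~\cite{PRS}, the module $X_+\wedge H\underline{\F}_2$ is
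  a wedge of modules~$S^{\C^j}\wedge H\underline{\F}_2$. Hence
  $H^{2c,c}(X;\F_2)$ surjects onto~$H^{2c}(X;\F_2)$, and $H^{2j+1,j}(X;\F_2)=0$
  for all~$j$. By finite generation, the groups~$H^{2j+1,j}(X;\Z)$ vanish after
  localising at~$2$.

  The slices of the $2$-local Real cobordism spectrum are sums of spectra
  $S^{\C^j}\wedge H\underline{\Z}_{(2)}$, see~\cite{HK,HHR}. So the obstructions
  to lifting a class from~$H^{2c,c}(X;\F_2)$ to~$MR^c(X)_{(2)}$ are finite in
  number and lie in these vanishing groups. Clearing an odd denominator, we see
  that every~$x\in H^{2c}(X;\F_2)$ lifts to~$MR^c(X)$. By Theorem~\ref{cycles},
  or by Theorem~\ref{submanifolds} if~$c=1$, it is the class of a finite cycle.
  For~$c=0$ we use the components of~$X$.

  The equivariant class of this cycle is
  $\sigma(x)+\sum_{j<c}\sigma(x_j)u^{2(c-j)}$ for some~$x_j\in H^{2j}(X;\F_2)$.
  The restriction of the $j$-th summand has leading term~$\kappa(x_j)u^{2c-j}$,
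  whereas \eqref{conj} contains no power of~$u$ above~$u^c$. Thus all~$x_j$
  vanish, and $\kappa(x)$ is the class of the real locus.
\end{proof}

\section{Remarks}
\noindent
For divisors without involution, Corollary~\ref{analytic} goes back to
Serre~\cite{Serre}. Grauert's Oka principle shows that Chern classes are
analytic, which settles the problem with rational coefficients for manifolds of
finite type, see Cornalba--Griffiths~\cite{CG}. Atiyah--Hirzebruch~\cite{AH}
found the first obstructions for integral classes, and Totaro~\cite{Totaro}
explained them through complex cobordism. In the real algebraic setting,
\eqref{conj} is due to Krasnov~\cite{Krasnov}; it is one of the constraints in
the real integral Hodge conjecture of Benoist--Wittenberg~\cite{BW}. Recently
Banecki~\cite{Ban1} has used Real-oriented cohomology theories to obstruct
algebraic approximation. We know of no earlier proof that the cobordism
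obstruction is the only one on Stein manifolds.

Borel--Haefliger asked whether the classes of cycles are generated by those of
non-singular subvarieties \cite[\S5.17]{BH}. For projective varieties this fails
in general~\cite{HRT}, and Koll\'ar--Voisin~\cite{KV} proved it for~$n<2c$. See
Benoist~\cite{Ben} for the real case, and Banecki~\cite{Ban2} for the
approximation of submanifolds of~$\R^n$ by real loci of non-singular complex
varieties. Our theorems do not apply to algebraic cycles, and we do not assert
anything about the integral Hodge conjecture.

The ``if'' part of Corollary~\ref{conjugation} is the argument by which Krasnov's
formula produces conjugation spaces, see \cite{FP} and van~Hamel~\cite{vH}. The
new part is the converse.

Several of the tools are borrowed. The induction over convex bumps and handles
and the gluing in Lemma~\ref{noncritical} follow the proofs of the Oka principle
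by Gromov~\cite{Gromov} and Forstneri\v c~\cite{F03,F17}. The shears in
Lemma~\ref{convex} are Gromov's. Lemma~\ref{discriminant} uses Vassiliev's
method~\cite{Vassiliev}, with the truncation introduced by
Mostovoy~\cite{Mostovoy}. Cutting one end off a cobordism by a function, as in
Lemma~\ref{homotopy}, is in the spirit of Tognoli's proof~\cite{Tognoli} of the
Nash conjecture. That cobordism should be modelled by finite cycles with
equations is suggested by the motivic theorem of
Elmanto--Hoyois--Khan--Sosnilo--Yakerson~\cite{EHKSY}, which we do not use.

The following example shows that analytic, invariant analytic and algebraic
classes can all be different.

\begin{example}\rm
  Let $X=(\C^*)^4$ with the involution~$z_i\mapsto1/\bar z_i$. The real
  locus~$T^4$ is $\cO(X)$-convex and an equivariant deformation retract. Take a
  real analytic embedding of~$\RP^2$ into a ball in~$T^4$. Its complexification
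  is an embedded cycle near~$T^4$, whose Pontryagin--Thom map extends to~$X$. By
  Theorem~\ref{runge}, there is a closed invariant complex surface~$Z\subset X$
  whose real locus approximates the given~$\RP^2$. The class of~$Z$
  in~$H^4(X;\Z)=\Z$ is the normal Euler number of~$\RP^2\subset\R^4$, which
  is~$\pm2$. This class is not algebraic, since algebraic cycles of positive
  codimension on~$(\C^*)^4$ are homologically trivial.

  The generator of~$H^4(X;\Z)$ is analytic by Corollary~\ref{analytic}, because
  $X$ is stably a wedge of spheres. But it is not the class of an invariant
  cycle. Otherwise, setting $u=0$ in~\eqref{conj} would exhibit the generator
  of~$H^4(T^4;\F_2)$ as a square.
\end{example}

\begin{thebibliography}{99}

\bibitem{AH} M.\,F.~Atiyah, F.~Hirzebruch, Analytic cycles on complex manifolds,
  \emph{Topology} \textbf{1} (1962), 25--45.

\bibitem{Ban1} J.~Banecki, Invariants of real affine varieties based on their
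  complexifications, arXiv:2605.22941.

\bibitem{Ban2} J.~Banecki, Optimal embedding dimension in the Nash--Tognoli
  theorem, arXiv:2605.22928.

\bibitem{Ben} O.~Benoist, On the subvarieties with nonsingular real loci of a
  real algebraic variety, \emph{Geom. Topol.} \textbf{28} (2024), 1693--1725.

\bibitem{BW} O.~Benoist, O.~Wittenberg, On the integral Hodge conjecture for real
  varieties,~I, \emph{Invent. Math.} \textbf{222} (2020), 1--77.

\bibitem{BM} E.~Bierstone, P.\,D.~Milman, Canonical desingularization in
  characteristic zero by blowing up the maximum strata of a local invariant,
  \emph{Invent. Math.} \textbf{128} (1997), 207--302.

\bibitem{BH} A.~Borel, A.~Haefliger, La classe d'homologie fondamentale d'un
  espace analytique, \emph{Bull. Soc. Math. France} \textbf{89} (1961), 461--513.

\bibitem{CG} M.~Cornalba, P.~Griffiths, Analytic cycles and vector bundles on
  non-compact algebraic varieties, \emph{Invent. Math.} \textbf{28} (1975),
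  1--106.

\bibitem{EHKSY} E.~Elmanto, M.~Hoyois, A.\,A.~Khan, V.~Sosnilo, M.~Yakerson,
  Modules over algebraic cobordism, \emph{Forum Math. Pi} \textbf{8} (2020), e14.

\bibitem{F03} F.~Forstneri\v c, Noncritical holomorphic functions on Stein
  manifolds, \emph{Acta Math.} \textbf{191} (2003), 143--189.

\bibitem{F17} F.~Forstneri\v c, \emph{Stein manifolds and holomorphic mappings},
  2nd ed., Springer, 2017.

\bibitem{FP} M.~Franz, V.~Puppe, Steenrod squares on conjugation spaces,
  \emph{C.~R. Math. Acad. Sci. Paris} \textbf{342} (2006), 187--190.

\bibitem{Gromov} M.~Gromov, Oka's principle for holomorphic sections of elliptic
  bundles, \emph{J. Amer. Math. Soc.} \textbf{2} (1989), 851--897.

\bibitem{vH} J.~van Hamel, Geometric cohomology frames on Hausmann--Holm--Puppe
  conjugation spaces, \emph{Proc. Amer. Math. Soc.} \textbf{135} (2007),
  1557--1564.

\bibitem{HRT} R.~Hartshorne, E.~Rees, E.~Thomas, Nonsmoothing of algebraic cycles
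  on Grassmann varieties, \emph{Bull. Amer. Math. Soc.} \textbf{80} (1974),
  847--851.

\bibitem{HHP} J.-C.~Hausmann, T.~Holm, V.~Puppe, Conjugation spaces,
  \emph{Algebr. Geom. Topol.} \textbf{5} (2005), 923--964.

\bibitem{HHR} M.\,A.~Hill, M.\,J.~Hopkins, D.\,C.~Ravenel, On the nonexistence of
  elements of Kervaire invariant one, \emph{Ann. of Math.} \textbf{184} (2016),
  1--262.

\bibitem{HK} P.~Hu, I.~Kriz, Real-oriented homotopy theory and an analogue of the
  Adams--Novikov spectral sequence, \emph{Topology} \textbf{40} (2001), 317--399.

\bibitem{Kahn} B.~Kahn, Construction de classes de Chern \'equivariantes pour un
  fibr\'e vectoriel R\'eel, \emph{Comm. Algebra} \textbf{15} (1987), 695--711.

\bibitem{KV} J.~Koll\'ar, C.~Voisin, Flat pushforwards of Chern classes and the
  smoothability of cycles below the middle dimension, \emph{Ann. of Math.}
  \textbf{200} (2024), 771--797.

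\bibitem{Krasnov} V.\,A.~Krasnov, On the equivariant Grothendieck cohomology of a
  real algebraic variety and its applications, \emph{Izv. Ross. Akad. Nauk Ser.
  Mat.} \textbf{58} (1994), 36--52.

\bibitem{Mostovoy} J.~Mostovoy, Truncated simplicial resolutions and spaces of
  rational maps, \emph{Q. J. Math.} \textbf{63} (2012), 181--187.

\bibitem{PRS} W.~Pitsch, N.~Ricka, J.~Scherer, Conjugation spaces are
  cohomologically pure, \emph{Proc. London Math. Soc.} \textbf{123} (2021),
  313--344.

\bibitem{Serre} J.-P.~Serre, Quelques probl\`emes globaux relatifs aux
  vari\'et\'es de Stein, in: \emph{Colloque sur les fonctions de plusieurs
  variables}, Bruxelles, 1953, 57--68.

\bibitem{Tognoli} A.~Tognoli, Su una congettura di Nash, \emph{Ann. Scuola Norm.
  Sup. Pisa} \textbf{27} (1973), 167--185.

\bibitem{Totaro} B.~Totaro, Torsion algebraic cycles and complex cobordism,
  \emph{J. Amer. Math. Soc.} \textbf{10} (1997), 467--493.

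\bibitem{Vassiliev} V.\,A.~Vassiliev, \emph{Complements of discriminants of
  smooth maps: topology and applications}, Amer. Math. Soc., 1992.

\end{thebibliography}

\end{document}
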